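\documentclass[notitlepage,10pt]{article}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\def\R{{\mathbb R}}
\def\S{{\mathbb S}}
\def\eps{\varepsilon}
\def\M{\mathfrak{M}}
\def\II{\mathrm{II}}
\def\sech{\operatorname{sech}}
\def\Div{\operatorname{div}}
\def\Proof{\noindent\textit{Proof. }}
\def\qed{$~\square$\goodbreak \medskip}

\title{On the existence and non-existence of embedded surfaces\\ of given genus with prescribed,\\ almost constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study closed embedded surfaces in Euclidean 3-space with mean curvature $1+\eps h(X)$, where $h$ has no symmetry and $\eps$ is small. We prove that, as $\eps\to0$, such surfaces converge to finite packings of unit balls in which the force produced by $h$ is balanced by non-negative tensions at the contact points. If the genus is bounded, it equals the number of independent cycles of the graph of the necks. Conversely, every non-degenerate packing of this kind is a limit of solutions. For generic $h$ with positive decay of inverse-power type, we obtain necessary and sufficient conditions for the persistence of Alexandrov's theorem and for the existence of embedded tori. The second criterion extends to every genus in the absence of self-stresses. No bound on the area or on the position of the surfaces is assumed.
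\end{abstract}

\section{Introduction and main results}

This paper deals with closed surfaces embedded in $\R^3$ whose mean curvature is a given function of the position, close to a constant. We ask which genera such surfaces can have.

When the function is constant, Alexandrov's theorem \cite{Alexandrov} allows only round spheres, and Wente's tori \cite{Wente} show that embeddedness is needed for this. Problem 59 in Yau's list \cite{Yau} asks for conditions on a function $H$ under which there is a closed surface of prescribed genus with mean curvature $H$. Sufficient conditions are known in genus zero \cite{TreibergsWei,CaldiroliMusina}. Min-max methods give solutions for large classes of functions and ambient spaces \cite{ZhouZhu,Mazurowski}, in some cases spheres \cite{MazurowskiZhou} or surfaces with an upper bound on the genus \cite{GaiaLi}, but they do not prescribe a positive genus.

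Near a constant, Ciraolo and Maggi \cite{CiraoloMaggi} proved that an embedded surface of bounded area is close to a union of tangent spheres; see also \cite{JulinNiinikoski}, and \cite{FigalliZhang} for the case of one sphere. These results do not say which unions occur for a given $H$, nor what the topology is near the tangency points. In the opposite direction, Butscher \cite{Butscher} glued spheres along a segment, for functions with axial symmetry.

Tori were considered by Caldiroli and Musso \cite{CaldiroliMusso}, for $H=1+A|X|^{-\beta}$ at infinity. Later Caldiroli, Iacopetti and Musso \cite{CIM} questioned an estimate used there. They proved that, for functions of this type, no solution lies in certain small neighborhoods of the Delaunay tori with many lobes and thin necks, and they suggested that Alexandrov's theorem keeps some rigidity under perturbation.

We show that rigidity and genus are both governed by a finite-dimensional equilibrium problem. Let
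\[
H_\eps=1+\eps h\,,\qquad h\in C^2(\R^3)\,,\qquad \Phi(p):=\int_{B_1(p)}h\,dX\,.
\]
An \textit{$H_\eps$-surface} is a compact, connected, embedded $C^2$ surface without boundary whose mean curvature equals $H_\eps$ at every point. A \textit{balanced configuration} $(p,\Gamma,t)$ consists of:
\begin{itemize}
\item points $p_1,\dots,p_N$, with $N\ge1$ and $|p_i-p_j|\ge2$ for $i\ne j$;
\item a connected graph $\Gamma$ on $\{1,\dots,N\}$, with $|p_i-p_j|=2$ for every edge $ij$;
\item \textit{tensions} $t_{ij}=t_{ji}\ge0$, one for each edge, such that
\end{itemize}
\begin{equation}\label{eq:balance}
\nabla\Phi(p_i)+\sum_{j\,:\,ij\in\Gamma}t_{ij}\,e_{ij}=0\quad(i=1,\dots,N)\,,\qquad e_{ij}:=\frac{p_j-p_i}{|p_j-p_i|}\,.
\end{equation}
Its \textit{genus} is $g(\Gamma):=\#\{\text{edges}\}-N+1$. We call $ij$ a \textit{touching pair} if $|p_i-p_j|=2$; it need not be an edge.

A graph is \textit{independent} at $p$ if it carries no self-stress, that is, if the equations $\sum_j\sigma_{ij}e_{ij}=0$, with real $\sigma_{ij}=\sigma_{ji}$ on the edges, force $\sigma=0$. A configuration is \textit{simple} if $\Gamma$ is independent and remains so when any one touching pair is added to it. Every configuration of genus $0$ or $1$ is simple (Lemma \ref{L:cycles}).

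At infinity we assume that, for some $\beta>0$ and some positive $A\in C^1(\S^2)$,
\begin{equation}\label{eq:decay}
h(X)=\frac{A(X/|X|)}{|X|^\beta}+h_1(X)\,,\qquad |h_1(X)|+|X||\nabla h_1(X)|=o(|X|^{-\beta})\,.
\end{equation}
We call $h$ \textit{generic} if it belongs to the residual set of Lemma \ref{L:generic}. Any $h$ can be made generic by an arbitrarily small perturbation which preserves \eqref{eq:decay}. Our main result is the following.

\begin{Theorem}\label{T:main}
Let $h$ satisfy \eqref{eq:decay}.
\begin{itemize}
\item[(i)] If there is no balanced configuration with $N\ge2$, then for small $\eps>0$ every $H_\eps$-surface is strictly convex and $C^2$-close to a unit sphere. If there is one and $h$ is generic, then non-convex $H_\eps$-surfaces exist for all small $\eps>0$.
\item[(ii)] Let $g\ge0$. If there is no balanced configuration of genus $g$, then for small $\eps>0$ there is no $H_\eps$-surface of genus $g$. If there is a simple one and $h$ is generic, then $H_\eps$-surfaces of genus $g$ exist for all small $\eps>0$.
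\end{itemize}
In particular, for generic $h$, embedded tori with mean curvature $1+\eps h$ exist for small $\eps>0$ if and only if there is a balanced configuration with exactly one cycle.
\end{Theorem}

Theorem \ref{T:main} rests on three results. The first describes all limits of solutions.

\begin{Theorem}\label{T:limit}
Let $h\in C^2(\R^3)$ and $\eps_k\to0^+$, and let $\Sigma_k$ be $H_{\eps_k}$-surfaces contained in a fixed ball. Then there is a balanced configuration $(p,\Gamma,t)$ such that, along a subsequence, $\Sigma_k$ converges to $\bigcup_i\partial B_1(p_i)$, in the Hausdorff distance and in $C^2$ away from the contact points. If the genera of the $\Sigma_k$ are bounded, then for large $k$ the surface $\Sigma_k$ has exactly one catenoidal neck for each edge of $\Gamma$, and its genus is $g(\Gamma)$.
\end{Theorem}

The second is a converse. Let $\Psi(p,t)$ be the vector formed by the left-hand sides of \eqref{eq:balance} and by the numbers $|p_i-p_j|-2$, $ij\in\Gamma$. A balanced configuration is \textit{non-degenerate} if all its tensions are positive and the square matrix $D\Psi(p,t)$ is invertible.

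\begin{Theorem}\label{T:glue}
Let $h\in C^2(\R^3)$, and let $(p,\Gamma,t)$ be a non-degenerate balanced configuration in which every touching pair is an edge. Then for all small $\eps>0$ there is an $H_\eps$-surface of genus $g(\Gamma)$, and these surfaces converge to $\bigcup_i\partial B_1(p_i)$ as $\eps\to0$.
\end{Theorem}

The third needs no smallness.

\begin{Theorem}\label{T:bound}
If $h$ satisfies \eqref{eq:decay}, there is a ball which contains every $H_\eps$-surface, for every $\eps\in(0,1]$.
\end{Theorem}

Some comments are in order. With $\eps=1$, Theorem \ref{T:bound} concerns the functions of \cite{CIM}, with $A>0$ and with the expansion valid in $C^1$. It excludes all large or distant embedded solutions, whatever their genus and shape. It says nothing on immersed surfaces or on the case $A<0$, which are included in the local result of \cite{CIM}.

Condition \eqref{eq:decay} enters Theorem \ref{T:main} only through Theorem \ref{T:bound}. Without it, the same criteria hold for families of surfaces which stay bounded as $\eps\to0$. For $g\ge2$ we do not decide whether a configuration which is not simple produces surfaces of the same genus, and the threshold for $\eps$ in part (ii) may depend on $g$. Examples of rigidity, and of existence in every genus, are given in Remark \ref{R:examples}.
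\medskip

The proof of Theorem \ref{T:limit} uses embeddedness twice. First, a barrier shows that the displacement of each sphere is bounded from below, so that a contact point can only pull, and only along the line of the centers. Second, near a contact point the surface has two sheets, and the gap between them is the sum of a strictly convex function and of logarithms with positive coefficients, one for each neck. Every neck must sit at a critical point of the regular part of the gap, and this is impossible for two or more necks.

Several tools are borrowed. Balancing of forces for constant mean curvature surfaces goes back to \cite{KKS,Kapouleas}; see \cite{Butscher,ButscherMazzeo} for chains of spheres. The function $\Phi$ is, up to a factor, the reduced energy of \cite{CaldiroliMusina}, where the case $N=1$ of Theorem \ref{T:glue} is treated. The decomposition into sheets and necks, and the forces between necks, are modelled on the work of Ros \cite{Ros} and Traizet \cite{Traizet} on minimal surfaces. The gluing uses the linear theory of Mazzeo and Pacard \cite{MazzeoPacard}, and Theorem \ref{T:bound} adapts the reflection and height estimates of \cite{Meeks,KKS}. Equations like \eqref{eq:balance} are familiar in the theory of hard spheres \cite{BBK}.
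\medskip

Section 2 contains some preliminaries. In Section 3 we derive \eqref{eq:balance}, and in Section 4 we count the necks. Section 5 is devoted to the construction of solutions. The theorems are proved in Section 6.

\subsubsection*{Notation and abbreviations}
\begin{itemize}
\item $X=(x,x_3)\in\R^2\times\R$. We write $B_r(p)$ for balls in $\R^3$ and $D_r(x)$ for discs in $\R^2$.
\item For $\Sigma=\partial\Omega$, $\nu$ is the outer normal, $\II$ the second fundamental form, $K$ the Gauss curvature and $\M$ the mean curvature, equal to $1$ on the unit sphere.
\item $T(\xi):=\xi/\sqrt{1+|\xi|^2}$. If $\Omega$ is locally $\{\pm x_3>u(x)\}$, then $2\M=\Div T(\nabla u)$.
\item $\omega$ denotes a point of $\S^2$. The radial graph $(1+u)\omega$ has mean curvature $1-\frac12(\Delta+2)u$, up to quadratic terms.
\item $\alpha\in(0,1)$ is fixed. Constants $C$ do not depend on $\eps$ or $k$. We pass to subsequences without further mention.
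\end{itemize}

\section{Preliminaries}

Let $S$ be a compact oriented surface with outer conormal $\eta$. Then
\begin{equation}\label{eq:stokes}
\int_{\partial S}\eta=-2\int_S\M\,\nu\,,\qquad\int_{\partial S}X\wedge dX=2\int_S\nu\,.
\end{equation}
The \textit{force} through a component $\gamma$ of $\partial S$ is $F(\gamma):=\int_\gamma\eta+\int_\gamma X\wedge dX$. It changes sign when $\gamma$ is seen from the other side, and
\begin{equation}\label{eq:force}
\sum_{\gamma\subset\partial S}F(\gamma)=-2\int_S(\M-1)\,\nu\,.
\end{equation}

We need two linear estimates.

\begin{Lemma}\label{L:weak}
Let $a$ be a bounded, symmetric, uniformly elliptic matrix field on a disc $D$, let $f\in L^\infty(D)$, and let $z\in H^1_0(D)$ solve $\Div(a\nabla z)=f$. Then $\|\nabla z\|_{L^{2,\infty}}\le C\|f\|_{L^1}$, where $C$ depends only on the ellipticity constants.
\end{Lemma}

\Proof
Write $f=\Div G$, where $G$ is the gradient of the Newtonian potential of $f$. Then $\|G\|_{L^{2,\infty}}\le C\|f\|_{L^1}$. By Meyers' theorem \cite{Meyers}, the map $G\mapsto\nabla z$ is bounded on $L^q$ for all $q$ in a neighborhood of $2$. By interpolation it is bounded on $L^{2,\infty}$.
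\qed

The Jacobi operator of the catenoid is a multiple of $\mathcal L:=\partial_{ss}+\partial_{\theta\theta}+2\sech^2s$. For $S\ge2$ and a function $w$ on $[-S,S]\times\S^1$, let $\|w\|_m$ be the supremum over $|s|\le S$ of $(\cosh S/\cosh s)^{3/2}$ times the $C^{m,\alpha}$ norm of $w$ on the unit neighborhood of $\{s\}\times\S^1$. Let $w^\perp$ be the part of $w$ with Fourier modes of order at least $2$ in $\theta$. The next lemma is essentially in \cite{MazzeoPacard}.

\begin{Lemma}\label{L:catenoid}
There is a linear map $f\mapsto w$ such that $\mathcal Lw=f$, $w^\perp(\pm S,\cdot)=0$ and $\|w\|_2\le C\|f\|_0$, with $C$ independent of $S$.
\end{Lemma}

\Proof
For the modes $0$ and $1$ we solve the ordinary differential equation with zero Cauchy data at $s=0$. The homogeneous solutions are $\tanh s$, $s\tanh s-1$ for the mode $0$, and $\sech s$, $\sinh s+s\sech s$ for the mode $1$. The kernel given by variation of constants is therefore $O(e^{|s|-|s'|})$, which is enough because $3/2>1$.

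On the higher modes $-\mathcal L$ is coercive, so the Dirichlet problem is solvable. The function $y(s)=\|w^\perp(s,\cdot)\|_{L^2}$ satisfies $y''\ge(4-2\sech^2s)y-\|f(s,\cdot)\|_{L^2}$ where it is positive. The function $b=\cosh^{3/2}s$ satisfies $b''-(4-2\sech^2s)b\le-b/2$. The maximum principle and Schauder estimates conclude the proof.
\qed

\section{The limit configuration}\label{S:limit}

In this section and in the next one, $\Sigma_k=\partial\Omega_k$ is as in Theorem \ref{T:limit}, and $H_k:=H_{\eps_k}$. By Minkowski's formula,
\[
|\Sigma_k|=\int_{\Omega_k}\Div(H_kX)\,dX=(3+o(1))|\Omega_k|\le C\,.
\]
Thus the areas are bounded, and $H_k-|\Sigma_k|/(3|\Omega_k|)\to0$ uniformly on $\Sigma_k$. Under these conditions \cite[Theorem 1.1]{CiraoloMaggi} gives a union $G$ of finitely many disjoint unit balls $B_1(p_i)$ such that $|\Omega_k\triangle G|\to0$, $|\Sigma_k|\to|\partial G|$, and $\Sigma_k\to\partial G$ in the Hausdorff distance.

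Hence $\Sigma_k\to\partial G$ as varifolds, with multiplicity one. By Allard's theorem \cite{Allard} and Schauder estimates, the convergence is $C^{2,\alpha}$ away from the contact points. We declare a touching pair to be an edge of $\Gamma$ if, for all large $k$, the two spheres are joined by $\Sigma_k$ inside a small fixed neighborhood of their contact point. The graph $\Gamma$ is connected because $\Sigma_k$ is connected.

\begin{Proposition}\label{P:balance}
There are tensions $t_{ij}\ge0$ on the edges of $\Gamma$ which satisfy \eqref{eq:balance}.
\end{Proposition}

\Proof
Let $S_i^r$ be $\S^2$ minus the geodesic discs of radius $r$ centered at the points $e_{ij}$, where $ij$ runs over the touching pairs. Fix a small $r_0$. For each $r>0$ and large $k$, the corresponding part of $\Sigma_k$ is a radial graph $p_i^k+(1+u_i^k(\omega))\omega$ over $S_i^r$. By the inverse function theorem we can choose the centers $p_i^k\to p_i$ so that
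\begin{equation}\label{eq:orth}
\int_{S_i^{r_0}}u_i^k\,\omega=0\,.
\end{equation}
Set $M_k:=\eps_k+\sum_i\sup_{S_i^{r_0}}|u_i^k|$. Then $M_k\to0$, and we may assume $\eps_k/M_k\to\kappa\in[0,1]$.
\smallskip

\textbf{Step 1:} $B_{1-CM_k}(p_i^k)\subset\Omega_k$. Only the directions close to some $e_{ij}$ need an argument. Choose $C_0$ so that $(1+C_0M_k)^{-1}<\min_{\Sigma_k}H_k$. Consider the cone with vertex $p_i^k$ over the disc of radius $2r_0$ about $e_{ij}$. Let $Q_\sigma$ be the part, inside this cone, of the sphere with radius $1+C_0M_k$ and center $p_i^k-\sigma e_{ij}$.

For a small fixed $\sigma_0$ we have $Q_{\sigma_0}\subset\Omega_k$. If $C_1$ is large, then $\partial Q_\sigma\subset\Omega_k$ for $C_1M_k\le\sigma\le\sigma_0$, by the definition of $M_k$. Let $\sigma$ decrease in this range. At a first interior contact with $\Sigma_k$, the mean curvature of $Q_\sigma$ would be at least $H_k$, which is false. So all these caps lie in $\Omega_k$, and the claim follows.
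\smallskip

\textbf{Step 2:} the linearized equation. By Step 1, $u_i^k\ge-CM_k$ on $S_i^r$, with $C$ independent of $r$. Moreover $u_i^k$ solves a linear elliptic equation with right-hand side $-2\eps_kh$, whose operator converges to $\Delta+2$. By Harnack's inequality and Schauder estimates, $u_i^k/M_k\to U_i$ in $C^2$ away from the points $e_{ij}$. The limit is bounded from below, and it solves $(\Delta+2)U_i=-2\kappa h(p_i+\omega)$ there.

Near $e_{ij}$, the function $U_i$ is the sum of a smooth function and of a superharmonic function bounded from below. The latter extends superharmonically across the puncture. Hence, as distributions on $\S^2$,
\begin{equation}\label{eq:U}
(\Delta+2)U_i=-2\kappa h(p_i+\omega)-2\sum_jt_{ij}\,\delta_{e_{ij}}\,,\qquad t_{ij}\ge0\,.
\end{equation}
Testing with $\omega$, we obtain
\begin{equation}\label{eq:kappa}
\kappa\nabla\Phi(p_i)+\sum_jt_{ij}e_{ij}=0\,.
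\end{equation}

\textbf{Step 3:} $t_{ij}=t_{ji}$, and $t_{ij}=0$ if $ij\notin\Gamma$. Let $\gamma_{ij}$ be the boundary curve of the graph over $S_i^r$ which surrounds $e_{ij}$. Extend $u_i^k$ to the missing disc $\mathcal D$, in such a way that $u_i^k/M_k$ converges in $C^2$ to some $\widetilde U$. Applying \eqref{eq:force} to the resulting cap, we find
\[
\frac{F(\gamma_{ij})}{M_k}\to-\int_{\mathcal D}\omega\,(\Delta+2)\widetilde U=2t_{ij}e_{ij}+O(r^2)\,.
\]
The last equality follows from \eqref{eq:U} and Green's formula, since $U_i$ and $\widetilde U$ have the same Cauchy data on $\partial\mathcal D$.

The part of $\Sigma_k$ between $\gamma_{ij}$ and $\gamma_{ji}$ has area $O(r^2)$. So \eqref{eq:force} gives $F(\gamma_{ij})+F(\gamma_{ji})=O(\eps_kr^2)$. If $ij\notin\Gamma$, each curve bounds by itself, and each force is $O(\eps_kr^2)$. Let $k\to\infty$ and then $r\to0$.
\smallskip

\textbf{Step 4:} $\kappa>0$. Multiplying \eqref{eq:kappa} by $p_i$ and summing, we get
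\begin{equation}\label{eq:virial}
\kappa\sum_ip_i\cdot\nabla\Phi(p_i)=2\sum_{ij\in\Gamma}t_{ij}\,.
\end{equation}
If $\kappa=0$, all the $t_{ij}$ vanish. Then $U_i$ is a linear function by \eqref{eq:U}, and $U_i=0$ by \eqref{eq:orth}. This contradicts $\kappa+\sum_i\sup_{S_i^{r_0}}|U_i|=1$. The required tensions are $t_{ij}/\kappa$.
\qed

\section{The structure of the necks}\label{S:necks}

We now assume that the genera are bounded. Since $|\II|^2=4\M^2-2K$, the Gauss--Bonnet theorem gives $\int_{\Sigma_k}|\II|^2\le C$.

Fix a contact point and choose coordinates in which the two balls are $B_1(0,0,\pm1)$. We work in the cylinder $\mathcal C=D_{r_0}(0)\times(-r_0,r_0)$, with $r_0$ small. By the monotonicity formula and the varifold convergence,
\begin{equation}\label{eq:density}
\limsup_{k\to\infty}\frac{|\Sigma_k\cap B_{\rho_k}(X_k)|}{\pi\rho_k^2}\le2\qquad\text{whenever }\rho_k\to0\,,\ X_k\to0\,.
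\end{equation}
From now on the index $k$ is mostly omitted.

\subsection{Two sheets joined by catenoids}

\begin{Lemma}\label{L:sheets}
There are $m\ge0$ points $q_j=(x_j,z_j)\to0$ and scales $\tau_j\to0$, with $\tau_i+\tau_j=o(|x_i-x_j|)$ for $i\ne j$, such that:
\begin{itemize}
\item[(i)] $(\Sigma_k-q_j)/\tau_j$ converges in $C^{2,\alpha}_{loc}$ to the catenoid $|x|=\cosh x_3$;
\item[(ii)] if $\rho\to0$ and $\tau_j=o(\rho)$, then $(\Sigma_k-q_j)/\rho$ converges to the plane $x_3=0$ with multiplicity two, in $C^{2,\alpha}_{loc}$ away from the limits of the points $(q_i-q_j)/\rho$;
\item[(iii)] $\Sigma_k\cap\mathcal C$ consists of one annulus over each disc $E_j:=D_{2\tau_j}(x_j)$, and of two disjoint graphs $\pm x_3=u_\pm(x)$ over $D_{r_0}(0)\setminus\bigcup_jE_j$, with $|\nabla u_\pm|\le1$.
\end{itemize}
\end{Lemma}

\Proof
\textbf{Step 1:} choice of the points. Let $d$ be the minimum of $r_0$ and of the distance from the points already chosen. If $d\,|\II|$ is unbounded on $\Sigma_k\cap\mathcal C$, we dilate by $|\II|$ about a maximum point of $d\,|\II|$. The limit is a complete, embedded minimal surface of finite total curvature, with a non-flat component.

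That component has at least two ends. By \eqref{eq:density} it has exactly two, it has multiplicity one, and there is no other component. By Schoen's theorem \cite{Schoen}, a connected embedded minimal surface with finite total curvature and two ends is a catenoid. Its center and its waist radius define a new point $q_j$ and a new scale $\tau_j$.

The product $d\,|\II|$ is bounded at distance $O(\tau_i)$ from an old point $q_i$. Hence $\tau_i+\tau_j=o(|q_i-q_j|)$. Each catenoid carries a definite amount of $\int|\II|^2$, so the process stops, and then $d\,|\II|\le C$. If $m=0$, the curvature is bounded and $\Sigma_k\cap\mathcal C$ consists of two graphs. Assume from now on that $m\ge1$.
\smallskip

\textbf{Step 2:} intermediate scales. With $\rho$ as in (ii), the dilated surfaces converge to a stationary varifold, smoothly away from finitely many points. Its density at the origin is at least $2$, by monotonicity and the presence of the catenoid. Its density at infinity is at most $2$, by \eqref{eq:density}. It is therefore a cone, smooth and embedded away from the vertex, that is, a plane with multiplicity two.
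\smallskip

\textbf{Step 3:} the planes are horizontal. Fix $j$ and order the scales $\tau_j$, $|q_i-q_j|$ and $r_0$. Let $\rho'=o(\rho'')$ be consecutive ones. By Step 2, for large $L$ the part of $\Sigma_k$ in $\{L\rho'\le|X-q_j|\le\rho''/L\}$ consists of two annuli, on which $|X-q_j||\II|$ is small. It suffices to show that the oscillation of $\nu$ on each of them tends to zero as $k\to\infty$ and then $L\to\infty$. Indeed, starting from the scale $r_0$ and moving inwards, this makes all the limit planes, and the ends of the catenoid, horizontal.

Take one of the annuli. Let $a_l$ be the integral of $|\II|^2$ on its part $\mathcal A_l$ where $2^l\le|X-q_j|\le2^{l+1}$. In $\mathcal A_l$ choose a generating loop whose Gauss image has length at most $C\sqrt{a_l}$. This image encloses a signed area $O(a_l)$.

The integral of $K$ between two such loops is the difference of the enclosed areas, modulo $4\pi$. The multiple of $4\pi$ vanishes for consecutive loops, because all terms are small, and hence it always vanishes. Since $|\II|^2=4\M^2-2K$, we obtain
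\[
\sum_{l<i<l'}a_i\le C\big(a_l+a_{l'}+4^{l'}\big)\,.
\]
Thus the sums $s_n=\sum_{|l-i|\le n}a_l$ satisfy $s_n\le\vartheta s_{n+1}+C4^{i+n}$, for some $\vartheta\in(\frac12,1)$. Iterating, we get
\[
a_i\le C\vartheta^{n(i)}\Big(\sup_la_l+(\rho''/L)^2\Big)\,,
\]
where $n(i)$ is the distance of $i$ from the ends of the range of indices. Hence $\sum_i(\sqrt{a_i}+2^i)$ is small. By interior estimates, this sum controls the oscillation of $\nu$.
\smallskip

\textbf{Step 4:} conclusion. We have proved (i) and (ii). They show that $|x_i-x_j|/|q_i-q_j|\to1$, and that over $E_j$ there is only the catenoidal annulus. At any other point of $\Sigma_k\cap\mathcal C$, dilate by the distance from the nearest $q_j$. The limit is the catenoid, a horizontal plane, or the two spheres, and in each case the slope is less than $1$. So the vertical projection is a two-fold covering of the perforated disc. Since $\Sigma_k$ is embedded, the two sheets are ordered, and (iii) follows.
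\qed

\subsection{Uniqueness of the neck}

\begin{Proposition}\label{P:one}
In Lemma \ref{L:sheets} one has $m\le1$.
\end{Proposition}

\Proof
Suppose that $m\ge2$. Set $s:=\max|x_i-x_j|$ and $\tau:=\sum_j\tau_j$, so that $s\to0$ and $\tau=o(s)$. The points $(x_j-x_1)/s$ converge to at least two distinct points $y_c$. Let $\widehat\tau_c$ be the sum of the $\tau_j$ which belong to the cluster $c$, and let $\mu_c:=\lim\widehat\tau_c/\tau$. Some $\mu_c$ may vanish, but $\sum_c\mu_c=1$.
\smallskip

\textbf{Step 1:} forces on one neck. Extend $u_\pm$ to $E_j$ as $C^2$ functions, with $|\nabla u_\pm|\le C$ and $|D^2u_\pm|\le C/\tau_j$. Then on $D_{r_0}(0)$
\[
\Div T(\nabla u_\pm)=2H_\pm+f_\pm\,,\qquad H_\pm(x):=H_k(x,\pm u_\pm(x))\,,\qquad|\nabla H_\pm|\le C\eps_k\,.
\]
The function $f_\pm$ is supported in the discs $E_j$. By Lemma \ref{L:sheets}--(i),
\[
\int_{E_j}|f_\pm|\le C\tau_j\,,\qquad\int_{E_j}f_\pm=2\pi\tau_j(1+o(1))\,.
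\]
The annulus over $E_j$ and the pair of caps over $E_j$ have the same boundary and the same conormal. By \eqref{eq:stokes}, the integral of $(\M-H_k(q_j))\nu$ has the same value on both. On the caps $\nu\,dA=(\nabla u_\pm,\mp1)\,dx$, and $H_k-H_k(q_j)=O(\eps_k\tau_j)$ over $E_j$. Therefore
\begin{equation}\label{eq:neck}
\int_{E_j}(f_+\nabla u_++f_-\nabla u_-)=O(\eps_k\tau_j^3)\,,\qquad\int_{E_j}(f_+-f_-)=O(\eps_k\tau_j^3)\,.
\end{equation}

\textbf{Step 2:} the sheets at the scale $s$. In this step and in the next one we drop the sign $\pm$. Let $v$ solve $\Div T(\nabla v)=2H$ in $D_{r_0}(0)$, with $v=u$ on the boundary. It exists by the implicit function theorem, and it converges to $1-\sqrt{1-|x|^2}$ in $C^{2,\alpha}$.

The difference $u-v$ solves an equation $\Div(a\nabla(u-v))=f$ as in Lemma \ref{L:weak}. So $\|\nabla(u-v)\|_{L^{2,\infty}}\le C\tau$. In the variable $y=(x-x_1)/s$, the matrix $a$ converges to the identity in $C^\alpha_{loc}$ away from the points $y_c$, by Lemma \ref{L:sheets}--(ii). Any limit of $(s/\tau)\nabla(u-v)$ is thus a gradient field in $L^{2,\infty}(\R^2)$ with divergence $2\pi\sum_c\mu_c\delta_{y_c}$. By Liouville's theorem,
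\[
\frac s\tau\,\nabla(u-v)(x_1+sy)\to\sum_c\mu_c\frac{y-y_c}{|y-y_c|^2}\,,
\]
locally uniformly away from the points $y_c$.

Let $\widehat x_c:=x_1+sy_c$. Let $\mathcal D_c$ be the disc with center $\widehat x_c$ and radius $\rho:=\frac s4\min_{c'\ne c''}|y_{c'}-y_{c''}|$. The oscillation of $\nabla u$ on $\partial\mathcal D_c$ is $O(s+\tau/s)$, and its mean value there is
\begin{equation}\label{eq:mean}
P_c=\nabla v(\widehat x_c)+\frac\tau s\,G_c+o\Big(s+\frac\tau s\Big)\,,\qquad G_c:=\sum_{b\ne c}\mu_b\frac{y_c-y_b}{|y_c-y_b|^2}\,.
\end{equation}

\textbf{Step 3:} the force on a cluster. We claim that
\begin{equation}\label{eq:cluster}
\int_{\mathcal D_c}f\,\nabla u=\Big(P_c+o\big(s+\tfrac\tau s\big)\Big)\int_{\mathcal D_c}f\,.
\end{equation}
The error is proportional to the size of the cluster, which matters when $\mu_c=0$.

Let $w$ solve $\Div T(\nabla w)=2H$ in $\mathcal D_c$, with $w=u$ on the boundary. It exists because, after dilation and subtraction of a constant, the data are small. Put $z:=u-w$. By Lemma \ref{L:weak}, $\|\nabla z\|_{L^{2,\infty}}\le C\widehat\tau_c$. As in Step 2, after dilation $z/\widehat\tau_c$ converges to $\log(|x-\widehat x_c|/\rho)$, in $C^1$ near the boundary.

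Let $n$ be the outer normal of $\mathcal D_c$. On $\partial\mathcal D_c$ we then have $\nabla z=z_nn$, and both $z_n$ and
\[
\psi:=(T(\nabla u)-T(\nabla w))\cdot n
\]
equal $(1+o(1))\widehat\tau_c/\rho$. Moreover $\int_{\partial\mathcal D_c}\psi=\int_{\mathcal D_c}f$.

Put $\mathcal S(\xi):=\xi\otimes T(\xi)-\sqrt{1+|\xi|^2}\,I$. For any $C^2$ function $u$ one has $\Div\mathcal S(\nabla u)=(\Div T(\nabla u))\nabla u$. Subtracting the identities for $u$ and $w$, we get
\[
\int_{\mathcal D_c}f\,\nabla u=\int_{\partial\mathcal D_c}\big(\mathcal S(\nabla u)-\mathcal S(\nabla w)\big)n+2\int_{\mathcal D_c}z\,\nabla H\,.
\]
The last term is $O(\eps_k\widehat\tau_cs^2)$. Along the segment $\xi=\nabla w+\lambda z_nn$, $0\le\lambda\le1$, one has $d(\mathcal S(\xi)n)=\xi\,d(T(\xi)\cdot n)$. Hence
\[
\big(\mathcal S(\nabla u)-\mathcal S(\nabla w)\big)n=\psi\,\nabla u-\big(\tfrac12+o(1)\big)z_n^2\,n\,.
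\]
The second term has integral $o(\widehat\tau_c^{\,2}/\rho)$, because $n$ has zero mean. The first has integral $P_c\int\psi+o(\widehat\tau_c(s+\tau/s))$, because $\psi$ is constant up to a factor $1+o(1)$. This proves \eqref{eq:cluster}.
\smallskip

\textbf{Step 4:} contradiction. Sum \eqref{eq:neck} over a cluster, and use \eqref{eq:mean} and \eqref{eq:cluster} for both sheets. For every $c$ we obtain
\begin{equation}\label{eq:critical}
\nabla(v_++v_-)(\widehat x_c)+\frac{2\tau}s\,G_c=o\Big(s+\frac\tau s\Big)\,.
\end{equation}
Choose $c,c'$ with $|y_c-y_{c'}|$ maximal, and let $e:=y_c-y_{c'}$. Then $(y_c-y_b)\cdot e>0$ for $b\ne c$, and $(y_b-y_{c'})\cdot e>0$ for $b\ne c'$. Since $\sum_b\mu_b=1$, it follows that $(G_c-G_{c'})\cdot e>0$.

Near the origin $D^2(v_++v_-)\ge I$. Subtracting \eqref{eq:critical} for $c$ and $c'$, and multiplying by $e$, we find
\[
s|e|^2+\frac{2\tau}s\,(G_c-G_{c'})\cdot e\le o\Big(s+\frac\tau s\Big)\,,
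\]
which is impossible.
\qed

\section{Surfaces near a balanced configuration}\label{S:glue}

\begin{Proposition}\label{P:glue}
Let $(p^*,\Gamma,t^*)$ be a non-degenerate balanced configuration. For small $\eps>0$ there are points $p_i^\eps\to p_i^*$, with
\begin{equation}\label{eq:gap}
|p_i^\eps-p_j^\eps|=2+\Big(\frac{2t^*_{ij}}\pi+o(1)\Big)\eps|\log\eps|\qquad(ij\in\Gamma)\,,
\end{equation}
and a closed, connected, immersed surface of genus $g(\Gamma)$ with mean curvature $H_\eps$, converging to $\bigcup_i\partial B_1(p_i^*)$. The surface is embedded in small fixed neighborhoods of the contact points of the edges. Elsewhere it consists of graphs of size $O(\eps)$ over the spheres $\partial B_1(p_i^\eps)$.
\end{Proposition}

The proof occupies this section. We solve the equation separately on the necks and on the spheres, and then match the solutions at the distance
\[
R:=\eps^{2/3}
\]
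from the axes of the necks. On sets of size $R$, H\"older norms are computed in the variable $x/R$.

\subsection{The parameters}

Since $D\Psi$ is invertible, the numbers $d_{ij}=|p_i-p_j|-2$, $ij\in\Gamma$, have independent differentials. We complete them to local coordinates, writing $p=p(y,d)$ with $p(0,0)=p^*$. Let $\Psi_1(y,t)$ be the left-hand side of \eqref{eq:balance} at $p(y,0)$. Its differential $J$ at $(0,t^*)$ is invertible.

Our parameters are $(y,t)$, in a small fixed closed ball about $(0,t^*)$, and, for each edge and each sign $\pm$,
\[
\sigma_\pm\in\R\,,\qquad c_\pm\in\R^2\,,\qquad\psi_\pm=\psi_\pm^\perp\in C^{2,\alpha}(\S^1)\,,
\]
subject to
\begin{equation}\label{eq:range}
|\sigma_\pm|\le C_1\eps\,,\qquad|c_\pm|\le\eps^{7/12}\,,\qquad\|\psi_\pm\|_{C^{2,\alpha}}\le\eps^{5/4}\,.
\end{equation}
The constant $C_1$ is chosen at the end. For small $\eps$, the other constants do not depend on it.

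For each edge $ij$, omitting the indices, put
\[
\tau:=\eps t/\pi\,,\qquad b_\pm:=\tau|\log\eps|+\sigma_\pm\,.
\]
Let $2+d$ be the distance between the points $(c_+,1+b_+)$ and $(c_-,-1-b_-)$. Then
\begin{equation}\label{eq:d}
d=2\tau|\log\eps|+O(\eps)\,.
\end{equation}
This determines $p=p(y,d)$. For each edge we choose Cartesian coordinates, depending continuously on the parameters, in which these two points are $p_i$ and $p_j$. Near the origin the two unit spheres are the graphs
\[
\pm x_3=v_\pm(x):=1+b_\pm-\sqrt{1-|x-c_\pm|^2}\,.
\]

\subsection{The necks}

Let $\mathcal P\psi$ be the harmonic extension of $\psi$ to $D_{2R}(0)$.

\begin{Lemma}\label{L:neck}
For each edge there is an embedded annulus with mean curvature $H_\eps$, lying over $\overline{D_{2R}(0)}$, whose part over $|x|\ge R/4$ consists of two graphs $\pm x_3=n_\pm(x)$. These satisfy
\begin{equation}\label{eq:n}
n_\pm=\tau\log\frac{2|x|}\tau+\mathcal P\psi_\pm+O(\eps^{4/3})\,,
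\end{equation}
in $C^{2,\alpha}$ for $R/4\le|x|\le R$, and uniformly for $|x|=2R$. On the circle $|x|=2R$ one has $n_\pm^\perp=\psi_\pm$.
\end{Lemma}

\Proof
Parametrize the catenoid of waist $\tau$ by $(r\cos\theta,r\sin\theta,\tau s)$, where $r=\tau\cosh s$, $|s|\le S$ and $\tau\cosh S=2R$. Move it by $wZ$, where $Z$ is a rotationally invariant field with $Z\cdot\nu=1$, vertical for $|s|\ge1$. The equation $\M=H_\eps$ becomes
\[
\mathcal Lw=-2r^2H_\eps+Q(w)\,.
\]
By scaling, on unit strips $Q$ is quadratic and of size $O(|w|^2/r)$, as a map from $C^{2,\alpha}$ to $C^{0,\alpha}$, as long as $w/r$ is small.

Let $w_0$ be equal, for $\pm s\ge1$, to the harmonic function of $(s,\theta)$ which has the value $-\psi_\pm\tanh S$ at $s=\pm S$ and decays away from that end. We cut it off in $|s|\le1$. Then $w_0=O(\eps^{5/4}(r/R)^2)$ and $\mathcal Lw_0=O(\eps^{5/4}(\tau/R)^2)$. In the norms of Lemma \ref{L:catenoid},
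\[
\|\mathcal Lw_0\|_0\le C\eps^{5/4}(\tau/R)^{1/2}\le C\eps^{17/12}\,,\qquad\|r^2H_\eps\|_0\le C\eps^{4/3}\,.
\]
On $\{\|w\|_2\le C\eps^{5/4}\}$ the nonlinear terms have Lipschitz constant $O(\eps^{5/4}/R)=O(\eps^{7/12})$. The contraction principle gives a solution with $\|w-w_0\|_2\le C\eps^{4/3}$ and $(w-w_0)^\perp=0$ at $s=\pm S$.

The surface is embedded because $w/r$ is small in $C^1$. For $r\ge R/4$ one has $n_\pm=\tau|s|-w/\tanh|s|$ and $\tau|s|=\tau\log(2r/\tau)+O(\eps^{5/3})$. This gives \eqref{eq:n}.
\qed

We now fill the hole in each sheet, and record the error as a source term. Fix a smooth radial function $\Lambda$ on $\R^2$, equal to $\log|x|$ for $|x|\ge1/4$, and set $\ell(x):=\tau\Lambda(x/R)$. In \eqref{eq:n}, replace $\tau\log(|x|/R)$ by $\ell$ and cut off the remainder between $|x|=R/2$ and $|x|=R/4$. This gives a function $\widetilde n_\pm$ on $D_{2R}(0)$, equal to $n_\pm$ for $|x|\ge R/2$. Define
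\begin{equation}\label{eq:f}
f_\pm:=\Div T(\nabla\widetilde n_\pm)-2H_\eps(x,\pm\widetilde n_\pm)\,.
\end{equation}
Then $f_\pm$ is supported in $|x|\le R/2$. Since $\eps^{4/3}=R^2$ and $\tau^3=o(R^4)$,
\begin{equation}\label{eq:f2}
f_\pm=\Delta\ell+O(1)\quad\text{in }C^{0,\alpha}\,,\qquad\int\Delta\ell=2\pi\tau\,.
\end{equation}

\subsection{The spheres}

Deform the $i$-th sphere to $p_i+\omega+u(\omega)Z(\omega)$. Here $Z\cdot\omega=1$, $Z$ is parallel to the axis of each incident neck in a fixed neighborhood of that neck, and $Z=\omega$ outside slightly larger neighborhoods. Near a neck the deformed sphere is the graph of
\[
m_\pm=v_\pm-Wu\,,\qquad W=\sqrt{1+|\nabla v_\pm|^2}\,.
\]
Through the coordinate $x$, the sources \eqref{eq:f} of the incident necks define a function $f$ on the sphere.

\begin{Lemma}\label{L:sphere}
For each $i$ there are a function $u$ and a vector $\lambda_i\in\R^3$ such that the deformed sphere satisfies $\M=H_\eps+\frac12f+\eps\lambda_i\cdot\omega$. Uniformly in the parameters,
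\begin{equation}\label{eq:lambda}
\tfrac{4\pi}3(\lambda_1,\dots,\lambda_N)=-\Psi_1(y,t)+o(1)\,.
\end{equation}
Away from the necks $u=O(\eps)$. Near a neck, $m_\pm\ge b_\pm+\tau\log|x|-C\eps$ for $|x|\ge R$, and there are constants $\kappa_\pm=O(\eps)$ such that
\begin{equation}\label{eq:m}
m_\pm=b_\pm+\kappa_\pm+\tau\log|x|-c_\pm\cdot x+O(\eps^{4/3}|\log\eps|)
\end{equation}
in $C^3$ on the circle $|x|=2R$.
\end{Lemma}

\Proof
Let $\varrho$ be the minimum of $1$ and of $R$ plus the distance from the points of the sphere which lie over $x=0$ at the incident necks. With H\"older seminorms taken on discs of radius $\varrho/2$, set
\begin{gather*}
\|u\|_{\mathscr X}:=\sup\Big(\frac{|u|}{1+|\log\varrho|}+\varrho|\nabla u|+\varrho^2|\nabla^2u|+\varrho^{2+\alpha}[\nabla^2u]_\alpha\Big)\,,\\
\|\xi\|_{\mathscr Y}:=\sup\frac{|\xi|+\varrho^\alpha[\xi]_\alpha}{1+R\varrho^{-3}}\,.
\end{gather*}
The function $R\varrho^{-3}$ is bounded in $L^1$. By Green's formula and Schauder estimates, the inverse of $\Delta+2$, modulo linear functions, is bounded from $\mathscr Y$ to $\mathscr X$ uniformly in $\eps$.

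The equation reads
\begin{equation}\label{eq:u}
(\Delta+2)u=-2\eps h(p_i+\omega)-f-2\eps\lambda_i\cdot\omega+Q(u)\,,
\end{equation}
and $\|f\|_{\mathscr Y}\le C\eps$. The mean curvature operator is quasilinear. So on $\{\|u\|_{\mathscr X}\le C\eps\}$ we have $Q(u)=O(\eps^2\varrho^{-3})$, more precisely $\|Q(u)\|_{\mathscr Y}\le C\eps^2/R=C\eps^{4/3}$, and $Q$ has Lipschitz constant $O(\eps^{1/3})$. The contraction principle gives a solution $u$ orthogonal to the linear functions. Testing \eqref{eq:u} with $\omega$ and using \eqref{eq:f2}, we obtain \eqref{eq:lambda}.

Let $U$ be equal to $-(\ell+\tau\log R)$ near each incident neck, and cut off at a fixed distance. In the coordinates $x$ the metric of the sphere is $I+\nabla v_\pm\otimes\nabla v_\pm$, with $|\nabla v_\pm|\le C(|x|+\eps^{7/12})$. Together with \eqref{eq:f2} and \eqref{eq:u}, this gives
\[
(\Delta+2)(u-U)=\xi_1+\xi_2\,,\qquad|\xi_1|\le C\eps(1+|\log\varrho|)\,,\qquad|\xi_2|\le C\eps^{4/3}R\varrho^{-3}\,.
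\]
The projection of $U$ on the linear functions is $O(\eps)$. By Green's formula, $u-U$ is the sum of a function of size $O(\eps)$ in $C^1$ and of a function of size $O(\eps^{4/3}|\log\eps|)$ in $L^\infty$.

The bound on $u$ and the lower bound on $m_\pm$ follow. For $R\le|x|\le4R$ we have
\[
v_\pm=b_\pm+\tfrac12|c_\pm|^2-c_\pm\cdot x+O(R^2)\,,\qquad W=1+O(\eps^{7/6})\,.
\]
Hence \eqref{eq:m} holds uniformly on this annulus. There $f=0$, and interior estimates for the equation of $m_\pm$ give \eqref{eq:m} in $C^3$ on $|x|=2R$.
\qed

\subsection{Matching}

\noindent\textit{Proof of Proposition \ref{P:glue}.}
On the circle $|x|=2R$, for each edge and each sign, split the difference into Fourier modes:
\[
m_\pm-n_\pm=\delta^0_\pm+\delta^1_\pm\cdot x+\delta^\perp_\pm\,.
\]
By \eqref{eq:n} and \eqref{eq:m},
\begin{gather*}
|\sigma_\pm-\delta^0_\pm|\le C\eps\,,\qquad|c_\pm+\delta^1_\pm|\le C\eps^{2/3}|\log\eps|\,,\\
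\|\psi_\pm+\delta^\perp_\pm\|_{C^3}=\|m_\pm^\perp\|_{C^3}\le C\eps^{4/3}|\log\eps|\,.
\end{gather*}
Consider the map
\[
\big((y,t),\sigma,c,\psi\big)\mapsto\Big((y,t)+\tfrac{4\pi}3J^{-1}\lambda,\ \sigma-\delta^0,\ c+\delta^1,\ \psi+\delta^\perp\Big)\,.
\]
Take the ball about $(0,t^*)$ small, then $C_1$ large, and then $\eps$ small. By the estimates above and by \eqref{eq:lambda}, the map sends the closed convex set of parameters into itself. Its range is precompact, by the $C^3$ bound. It is continuous, by this compactness and by uniqueness in the two contraction arguments. Schauder's theorem gives a fixed point.

At the fixed point $\lambda=0$, and $m_\pm=n_\pm$ on $|x|=2R$. So $m_\pm$ and $\widetilde n_\pm$ solve the same equation
\[
\Div T(\nabla u)=2H_\eps(x,\pm u)+f_\pm
\]
in $D_{2R}(0)$, with the same boundary values. The disc is small, so they coincide by the maximum principle.

We remove the graphs over $D_{2R}(0)$ from the deformed spheres and insert the annuli of Lemma \ref{L:neck}. The two parts agree for $R/2\le|x|\le2R$. The result is a closed immersed surface with mean curvature $H_\eps$, and it has genus $g(\Gamma)$. Near a neck, for $|x|\ge R$,
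\[
m_++m_-\ge2\tau\log(R/\eps)-O(\eps)>0\,,
\]
so the surface is embedded there. Finally, \eqref{eq:lambda} gives $\Psi_1(y,t)\to0$. Hence $(y,t)\to(0,t^*)$, and \eqref{eq:gap} follows from \eqref{eq:d}.
\qed

\section{Proof of Theorems \ref{T:main}--\ref{T:bound}}

\noindent\textit{Proof of Theorem \ref{T:limit}.}
The first assertion was proved in Section \ref{S:limit}. If the genera are bounded, Lemma \ref{L:sheets} and Proposition \ref{P:one} show that there is one neck at the contact point of each edge, and none at the other contact points. Thus $\Sigma_k$ is made of $N$ spheres joined by one tube for each edge, and its genus is $g(\Gamma)$.
\qed

\noindent\textit{Proof of Theorem \ref{T:glue}.}
Spheres which are not joined by an edge stay at a positive distance. So the surface of Proposition \ref{P:glue} is embedded.
\qed

\noindent\textit{Proof of Theorem \ref{T:bound}.}
Write $H=H_\eps$. Since $A>0$, by \eqref{eq:decay} there is $\gamma>0$ such that $e\cdot\nabla H(X)<0$ whenever $|X|$ is large and $|e-X/|X||\le\gamma$.

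Let $\Sigma=\partial\Omega$ be an $H_\eps$-surface, and suppose that $L:=\max_\Sigma|X|$ is large. Let $Le\in\Sigma$, with $|e|=1$. For $\lambda\ge L-3$, the cap $\Sigma_\lambda=\Sigma\cap\{X\cdot e\ge\lambda\}$ and its mirror image in the plane $X\cdot e=\lambda$ lie within distance $\sqrt{6L}+6$ from $Le$. In this ball $e\cdot\nabla H<0$. So, off the plane, the mean curvature of the reflected cap is strictly less than $H$.

Let $\lambda$ decrease from $L$ to $L-3$, as in Alexandrov's method. The reflected cap cannot touch $\Sigma$ from inside at a point off the plane. Nor can $\Sigma$ become orthogonal to the plane: by Hopf's lemma the two surfaces would coincide locally, against the strict inequality. Therefore $\nu_e:=\nu\cdot e\ge0$ on $\Sigma_{L-3}$.

Let $z:=X\cdot e-L+3$. On $\Sigma_{L-3}$ we have $\Delta_\Sigma z=-2H\nu_e$ and
\[
\Delta_\Sigma\nu_e=2\nabla_\Sigma H\cdot e-|\II|^2\nu_e\le-(2H^2-2|\nabla H|)\,\nu_e\,.
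\]
Since $H$ is close to $1$ and $\nabla H$ is small, $z/2-\nu_e$ is subharmonic. It is non-positive on the boundary, so $z\le2$. But $z=3$ at the point $Le$. Hence $L$ is bounded, independently of $\eps\in(0,1]$.
\qed

For Theorem \ref{T:main} we need two more lemmas.

\begin{Lemma}\label{L:cycles}
A connected graph of touching pairs with at most two independent cycles is independent. In particular, balanced configurations of genus $0$ or $1$ are simple.
\end{Lemma}

\Proof
Let $\Gamma'$ be a component of the support of a non-zero self-stress. It has no vertex of degree one, and a vertex of degree two is the midpoint of its neighbors. So every extreme point of the convex hull of its vertices has degree at least three. The vertices are then not collinear, and there are at least three extreme points. Thus $2g(\Gamma')-2=\sum_i(\deg i-2)\ge3$, and $\Gamma'$ has at least three independent cycles.
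\qed

Given a graph $\Gamma$, let $V_\Gamma$ be the set of $N$-tuples of distinct points at which $\Gamma$ is independent and all its edges have length $2$. It is a real analytic manifold.

\begin{Lemma}\label{L:generic}
There is a set $\mathscr G\subset C^2(\R^3)$ with the following property. If $h\in\mathscr G$, $\Gamma$ is any graph, $p\in V_\Gamma$ and $\Psi(p,t)=0$, then:
\begin{itemize}
\item[(i)] $D\Psi(p,t)$ is invertible, and no $t_{ij}$ vanishes;
\item[(ii)] for every touching pair, the distance is identically $2$ on $V_\Gamma$ near $p$.
\end{itemize}
The set $\mathscr G$ is a countable intersection of sets which are open in $C^2_{loc}$ and can be reached from any $h$ by arbitrarily small smooth perturbations with fixed compact support.
\end{Lemma}

By Baire's theorem, $\mathscr G$ is residual in $C^2_{loc}$. It is also residual in $h+\mathscr B$, for any $h$, where $\mathscr B$ is the closure of $C_c^\infty$ in any weighted $C^2$ norm.
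\medskip

\Proof
By analyticity, the set $\mathscr N\subset V_\Gamma$ where (ii) fails is closed and has measure zero. Fix $p^0\in V_\Gamma$. The spheres $\partial B_1(p_i^0)$ are distinct, so the map $h\mapsto(\nabla\Phi(p^0_i))_i$ sends $C_c^\infty$ onto $\R^{3N}$. Choose $h^1,\dots,h^{3N}$ which are sent to a basis.

For $p\in V_\Gamma$ near $p^0$ and any real $t$, there is a unique $a(p,t)\in\R^{3N}$ such that $\Psi(p,t)=0$ for the function $h+\sum_la_lh^l$. The map $a$ is $C^1$, between manifolds of dimension $3N$. Its differential is invertible exactly when the corresponding $D\Psi$ is. By Sard's theorem almost every value is regular. Almost every value also avoids the image of the null set where $p\in\mathscr N$ or some $t_{ij}$ vanishes.

So (i) and (ii) hold, for $p$ in a compact neighborhood of $p^0$, after an arbitrarily small perturbation. This condition is open in $h$, because $t$ is determined continuously by $p$ and $h$. Countably many such neighborhoods cover all the $V_\Gamma$.
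\qed

\noindent\textit{Proof of Theorem \ref{T:main}.}
The first assertions of (i) and (ii) follow by contradiction from Theorems \ref{T:bound} and \ref{T:limit}. From now on $h\in\mathscr G$.

Let $(p,\Gamma,t)$ be simple. It is non-degenerate by Lemma \ref{L:generic}--(i). Suppose that a touching pair is not an edge. By Lemma \ref{L:generic}--(ii), the differential of its distance is a linear combination of those of the edges. This is a self-stress, contrary to simplicity. So Theorem \ref{T:glue} applies. This completes the proof of (ii), and the statement on tori follows from Lemma \ref{L:cycles}.

To complete (i), let $p$ be the centers of any balanced configuration with $N\ge2$. We must select an independent graph in such a way that the other contacts open up. Let $\mathcal E$ be the set of all touching pairs. For $v\in\R^{3N}$ put
\[
(\mathcal Rv)_{ij}:=e_{ij}\cdot(v_j-v_i)\qquad(ij\in\mathcal E)\,.
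\]
The solutions $t\ge0$ of \eqref{eq:balance} on $\mathcal E$ form the non-empty polyhedron
\[
\Pi=\{t\ge0:\ \mathcal R^Tt=(\nabla\Phi(p_i))_i\}\,.
\]
It is bounded, by \eqref{eq:virial} with $\kappa=1$. It does not contain $0$, by Lemma \ref{L:generic}--(i) applied to a single touching pair.

Let $t^*$ be a point of $\Pi$ with maximal Euclidean norm. It is a vertex, so its support $\mathcal E^*$ is independent. It is also the only maximum point of the linear function $t\mapsto t^*\cdot t$ on $\Pi$. By the Goldman--Tucker theorem \cite{GoldmanTucker}, a solvable linear program and its dual have a strictly complementary pair of solutions. Here this gives $v$ such that
\begin{equation}\label{eq:open}
(\mathcal Rv)_{ij}=t^*_{ij}\quad\text{on }\mathcal E^*\,,\qquad(\mathcal Rv)_{ij}>0\quad\text{on }\mathcal E\setminus\mathcal E^*\,.
\end{equation}
Keep one connected component $\Gamma$ of $\mathcal E^*$ and discard the other balls. We obtain a balanced configuration with at least two balls. It is non-degenerate by Lemma \ref{L:generic}--(i), and we apply Proposition \ref{P:glue} to it.

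Let $kl$ be a remaining touching pair which is not an edge. By Lemma \ref{L:generic}--(ii), the function $|p_k-p_l|-2$ vanishes identically for $d=0$, in the coordinates $(y,d)$ of Section \ref{S:glue}. By \eqref{eq:open}, its derivative with respect to $d$ in the direction $t^*$ is $(\mathcal Rv)_{kl}$. Then \eqref{eq:gap} gives
\[
|p^\eps_k-p^\eps_l|-2=\Big(\frac2\pi(\mathcal Rv)_{kl}+o(1)\Big)\eps|\log\eps|\,.
\]
This is positive and much larger than the displacement $O(\eps)$ of the two spheres near that point. So the surface is embedded. It is not convex, since it converges to a union of at least two spheres.
\qed

\begin{Remark}\label{R:examples}
(i) If $(p-p_0)\cdot\nabla\Phi(p)<0$ for some $p_0$ and all $p\ne p_0$, then \eqref{eq:virial}, written with origin at $p_0$, forces $N=1$. Under \eqref{eq:decay} and for small $\eps$, all $H_\eps$-surfaces are then almost round spheres. This is a version of Alexandrov's theorem which requires no symmetry of $h$.
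\smallskip

(ii) Every genus $g$ occurs. Place $g+2$ centers at the vertices of a straight planar strip of $g$ equilateral triangles with side $2$, and let $\Gamma$ consist of all touching pairs. Removing the end vertices one at a time shows that $\Gamma$ is independent. The first and second derivatives of the functions $\mathbf 1_{B_1(p_i)}$ are linearly independent, as one sees by Fourier transform. So we can choose $h$ satisfying \eqref{eq:decay} and such that \eqref{eq:balance} holds with $t_{ij}=1$ and $D^2\Phi(p_i)=LI$, for any given $L$. For large $L$ this configuration is non-degenerate. Theorem \ref{T:glue} then applies to $h$ and to every function which is $C^2$-close to it near the balls.
\end{Remark}

\end{document}
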